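\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{remarks}[equation]{Remarks}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}

\title{Milnor--Wood inequality, twisted Higgs bundles, and ball quotients}
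\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Higgs bundle is a quiver bundle twisted by the tangent bundle, with commuting components. It induces, on the projectivized tangent bundle, a Higgs bundle twisted by a line bundle. In this paper we prove that this operation preserves semistability for an explicit polarization, provided that the tangent bundle is semistable of negative slope. We deduce the sharp Milnor--Wood inequality for representations of fundamental groups of varieties of general type in Hermitian Lie groups of any rank, and show that equality occurs only for ball quotients. We also prove the conjecture of Burger and Iozzi that maximal representations of lattices in $\SU(n,1)$, $n\geq2$, are standard, with no cocompactness assumption.
\end{abstract}

\section*{Introduction}

A \emph{twisted Higgs bundle} consists of a holomorphic vector bundle $E$ and a morphism $\phi:E\otimes T\to E$, where $T$ is a second, fixed, vector bundle. It is a twisted quiver bundle in the sense of \'Alvarez-C\'onsul and Garc\'{\i}a-Prada \cite{AG}, for the quiver with one vertex and one arrow. The Higgs bundles of non-abelian Hodge theory are twisted by the tangent bundle, and their components $\phi_x$, $x\in T$, commute. Evaluating $\phi$ on a varying line $L\subset T$ gives a Higgs bundle on $\PP(T)$ twisted by a line bundle, which behaves numerically like a Higgs bundle on a curve. In this paper we prove that, when the $\phi_x$ commute and $T$ is semistable of negative slope, this construction preserves semistability for one explicit polarization (Theorem \ref{thm:P}). Inequalities known on a curve of genus $g$ can thus be carried over to an $n$-dimensional variety $X$ with ample canonical class, with $2g-2$ replaced by $2K_X^n/(n+1)$.

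The main inequality of this kind concerns representations $\rho$ of the fundamental group in the automorphism group $G$ of a bounded symmetric domain of rank $r$. The K\"ahler class of the domain defines the \emph{Toledo invariant} $\tau(\rho)$. On a curve one has the \emph{Milnor--Wood inequality} $|\tau(\rho)|\leq r(2g-2)$, and the representations attaining the bound are called \emph{maximal} (see \cite{BIW}, and \cite{BGG,BGR} for the approach through Higgs bundles). Koziarz and Maubon \cite{KM2} defined $\tau(\rho)$ for varieties of general type, using the canonical model $X$. For classical target groups of rank at most two they proved that
$$
|\tau(\rho)|\leq \frac{2r}{n+1}\,K_X^n ,
$$
and that equality forces $X$ to be a ball quotient. Costantini and Greb \cite{CG} extended this to klt varieties, again in rank at most two. As far as we know, the case of higher rank has remained open. We prove the inequality, and describe the case of equality, for every $G$, classical or exceptional, and for every log canonical $X$ with $K_X$ ample (Theorem \ref{thm:MW} and Corollary \ref{cor:general-type}).

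The problem has a longer history when the fundamental group is a lattice $\Gamma\subset\SU(n,1)$, $n\geq2$. Here the inequality is due to Burger and Iozzi \cite{BI1}. They conjectured that every maximal representation is \emph{standard}, that is, extends to $\SU(n,1)$ up to a compact factor. For targets of rank one this is a theorem of Corlette \cite{C}, Burger and Iozzi \cite{BI2}, and Koziarz and Maubon \cite{KM1}. Pozzetti \cite{P} treated Zariski dense representations in $\SU(p,q)$, $p\neq q$. For cocompact $\Gamma$, the conjecture was proved by Koziarz and Maubon \cite{KM3} for classical targets, and by Chaput and Maubon \cite{CM} for the exceptional ones. We know of no proof for non-uniform lattices and arbitrary targets. The minimal compactification of a ball quotient is log canonical, so our theorem gives the conjecture for all lattices (Corollary \ref{cor:lattices}).

Another application concerns the question, raised in \cite{AG}, of which ranks, degrees and parameters admit semistable quiver bundles. For holomorphic chains on a curve, necessary inequalities were found by Garc\'{\i}a-Prada and Heinloth \cite{GH}, and shown to be sufficient in the range relevant to Higgs bundles in \cite{BGGH}. We show that the same inequalities constrain variations of Hodge structure in any dimension (Corollary \ref{cor:chains}).

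The idea of passing to the projectivized tangent bundle is due to Koziarz and Maubon \cite{KM3}. They obtain semistability from the foliation by complex geodesics and its invariant transverse measure, which are available only for ball quotients. We use instead the second fundamental form of a maximal destabilizing subsheaf, as in the proof of the Grauert--M\"ulich theorem \cite[\S3.1]{HL}. The new observation is that commutativity makes this form one half of a morphism of Higgs sheaves. The tensor product theorem, which follows from the Hitchin--Kobayashi correspondence of \cite{AG}, then forces it to vanish.

\section{Twisted Higgs bundles}\label{sec:higgs}

In this section we fix our terminology and collect the general facts that we need. All varieties are complex.

\subsection{Twisted Higgs sheaves}

Let $Y$ be a smooth projective variety, $h$ an ample rational class, and $M$ a vector bundle on $Y$. Degrees and slopes are computed with $h^{\dim Y-1}$.

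\begin{definition}
An \emph{$M$-twisted Higgs sheaf} is a torsion-free coherent sheaf $E$ with a morphism $\phi:E\otimes M\to E$. A local section $x$ of $M$ defines an endomorphism $\phi_x$ of $E$. The Higgs sheaf is \emph{commuting} if $\phi_x\phi_y=\phi_y\phi_x$ for all $x,y$. A subsheaf is \emph{invariant} if every $\phi_x$ preserves it. The Higgs sheaf is \emph{semistable} if $\mu(F)\leq\mu(E)$ for every non-zero invariant subsheaf $F$.
\end{definition}

If $E$ is not semistable, it has a \emph{maximal destabilizing subsheaf} $F$. This is a proper, saturated, invariant and semistable subsheaf, whose slope exceeds $\mu(E)$ and the slope of every non-zero invariant subsheaf of $E/F$.

The tensor product of $(E,\phi)$ and $(E',\phi')$ carries the field $\phi\otimes1+1\otimes\phi'$. A vector bundle given without a field is understood to have the zero field.

\subsection{Restrictions and tensor products}

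The following is the Mehta--Ramanathan theorem for sheaves with operators (see \cite{L} and \cite[Appendix A]{GKPT}, which extend \cite[Lemma 3.7]{S}).

\begin{lemma}\label{lem:restriction}
Given finitely many semistable $M$-twisted Higgs sheaves on $Y$, their restrictions to a general complete intersection curve, cut out by suitable large multiples of $h$, are semistable $M$-twisted Higgs bundles. \qed
\end{lemma}

\begin{lemma}\label{lem:tensor}
The tensor product of two semistable $M$-twisted Higgs sheaves, one of which is locally free, is semistable.
\end{lemma}

\begin{proof}
We argue as in \cite[\S5.2]{AG}. Suppose first that $Y$ is a curve and that both factors are stable. Fix a metric on $M$. By \cite[Theorem 3.1]{AG}, each factor has a hermitian metric for which $\sqrt{-1}\Lambda F+[\phi,\phi^*]$ is a constant scalar. This expression is additive under tensor products, so the product is polystable by the same theorem. Jordan--H\"older filtrations give the semistable case. In higher dimension, restrict the factors and any invariant subsheaf of the product to a curve as in Lemma \ref{lem:restriction}.
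\end{proof}

In particular, let $T$ be a semistable bundle of slope $-m$ on a curve, and $\Delta$ a line bundle. Every non-zero locally free quotient $R$ of $\Delta\otimes T^{\otimes j}$ satisfies
\begin{equation}\label{eq:quotient}
\mu(R)\geq\deg\Delta-jm .
\end{equation}

\subsection{Harmonic metrics}

Let $(E,\theta)$ be a Higgs bundle on a smooth projective curve $C$, twisted by $T_C$. A \emph{harmonic metric} is a solution of Hitchin's equation $F+[\theta,\theta^*]=0$.

\begin{lemma}\label{lem:harmonic}
Suppose that $(E,\theta)$ has a harmonic metric.
\begin{enumerate}
\item[(i)] Every invariant subsheaf has degree $\leq0$. One of degree $0$ is a subbundle preserved by the Chern connection and by $\theta^*$, and its induced metric is harmonic.
\item[(ii)] If $E=\bigoplus E_j$ holomorphically and $\theta$ maps $E_j$ to $E_{j+1}$, then $\theta^*$ maps $E_j$ to $E_{j-1}$.
\end{enumerate}
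\end{lemma}

\begin{proof}
Part (i) is the Chern--Weil formula of \cite[\S3.2]{AG}. For (ii), two harmonic metrics differ by an automorphism of $(E,\theta)$ \cite[Theorem 3.1]{AG}. By (i), applied to the line that it spans in $\operatorname{End}E$, this automorphism also commutes with $\theta^*$. Hence $\theta^*$ is the same for all harmonic metrics. For $|z|=1$, let $u_z$ act on $E_j$ by $z^j$. Then $u_z\theta u_z^{-1}=z\theta$, so $u_z$ takes harmonic metrics to harmonic metrics. Therefore $u_z\theta^*u_z^{-1}=\bar z\theta^*$.
\end{proof}

\section{Semistability on the projective bundle}\label{sec:P}

Throughout this section, $C$ is a smooth projective curve and $T$ is a semistable vector bundle on $C$ of rank $n\geq2$ and slope $-m<0$. We set
\begin{equation}\label{eq:lambda}
\lambda=\frac{2nm}{n+1}=\frac{2\deg T^*}{n+1}.
\end{equation}
Let $\pi:P\to C$ be the bundle of lines in $T$, and $L\subset\pi^*T$ the tautological line bundle. Let $\xi=c_1(L^{-1})$, and let $\eta$ be the class of a fibre. We polarize $P$ by
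$$
h=\xi-\tfrac{\lambda}{2}\,\eta ,
$$
which is ample by \S\ref{sub:prelim} below. If $(E,\phi)$ is a $T$-twisted Higgs bundle, the restriction of $\pi^*\phi$ to $\pi^*E\otimes L$ makes $\pi^*E$ an $L$-twisted Higgs bundle.

\begin{theorem}\label{thm:P}
If $(E,\phi)$ is a semistable commuting $T$-twisted Higgs bundle on $C$, then the $L$-twisted Higgs bundle $\pi^*E$ is semistable with respect to $h$.
\end{theorem}

\begin{remark}
The polarization is optimal. Let $E=\cO\oplus T$, with $\phi_x(1)=x$ and $\phi_xT=0$. This is commuting and stable, of slope $-\lambda/2$. By \eqref{eq:degrees} below, the invariant subbundle $\cO\oplus L\subset\pi^*E$ also has slope $-\lambda/2$. It is destabilizing for every ample class $\xi-s\eta$ with $s>\lambda/2$.
\end{remark}

\subsection{Preliminaries}\label{sub:prelim}

We have $\xi^n=nm$, $\xi^{n-1}\eta=1$ and $\eta^2=0$. Since $T$ is semistable, the class $\xi_0=\xi-m\eta$ is nef, and so is the twist of $T$ by a rational divisor of degree $m$ \cite[Theorem 3.1]{Mi}. Hence $h=\xi_0+\frac{m}{n+1}\eta$ is ample. Moreover $\xi_0^n=0$, $h^{n-1}\eta=1$ and $h^{n-1}\xi=nm-(n-1)\lambda/2=\lambda$. Thus, for a bundle $E$ on $C$,
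\begin{equation}\label{eq:degrees}
\deg\pi^*E=\deg E,\qquad \deg L=-\lambda .
\end{equation}

Let $S=T_{P/C}$ be the relative tangent bundle. Let $J=\cO\oplus L$, with the $L$-twisted field that maps $\cO\otimes L$ identically to $L$ and kills $L$.

\begin{lemma}\label{lem:SJ}
The $L$-twisted Higgs bundle $S\otimes J$ is semistable of slope $0$.
\end{lemma}

\begin{proof}
The only saturated invariant subsheaf of rank one in $J$ is $L$, so $J$ is stable, of slope $-\lambda/2$. Since $c_1(S)=n\xi_0$,
$$
\mu(S)=\frac{n(\lambda-m)}{n-1}=\frac\lambda2 .
$$
By Lemma \ref{lem:tensor} it remains to show that $S$ is semistable. The class $h^{n-1}$ is a positive combination of $\xi_0^{n-2}\eta$ and $\xi_0^{n-1}$, so it is enough to check semistability for each of these. The first is the class of a line in a fibre, and the tangent bundle of $\PP^{n-1}$ is semistable. For the second, $S$ is a quotient of $\pi^*T\otimes L^{-1}$, which is nef. So every torsion-free quotient of $S$ has non-negative degree against $\xi_0^{n-1}$, while $c_1(S)\xi_0^{n-1}=n\xi_0^n=0$.
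\end{proof}

\subsection{Commutativity implies descent of the destabilizing subsheaf}

\begin{proof}[Proof of Theorem \ref{thm:P}]
Suppose that $\pi^*E$ is not semistable. Let $F$ be its maximal destabilizing subsheaf, and $F''=\pi^*E/F$. We write $s$, $w$ for local sections of $F$, $S$, and $v,v'$ for local sections of $L$.

Sections of a bundle pulled back from $C$ can be differentiated along the fibres of $\pi$. This gives the second fundamental form
$$
\sigma:F\otimes S\to F'',\qquad \sigma_w(s)=w(s)\bmod F,
$$
and an isomorphism $S\otimes L\cong\pi^*T/L$, which sends $w\otimes v$ to $w(v)\bmod L$. Since $F$ is preserved by the $\phi_v$, there is also a morphism
$$
\chi:F\otimes S\otimes L\to F'',\qquad \chi_{w,v}(s)=\phi_{w(v)}s\bmod F .
$$
These satisfy
\begin{equation}\label{eq:key}
\sigma_w\phi_v-\phi_v\sigma_w=\chi_{w,v},\qquad\qquad
\chi_{w,v}\,\phi_{v'}-\phi_{v'}\chi_{w,v}=0 .
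\end{equation}
The first identity is the Leibniz rule $w(\phi_vs)=\phi_{w(v)}s+\phi_vw(s)$. The second holds because $\phi$ is commuting.

Now consider
$$
\Psi=\sigma\oplus(-\chi):\ F\otimes S\otimes J=(F\otimes S)\oplus(F\otimes S\otimes L)\longrightarrow F''.
$$
The field of the source, evaluated on $v$, sends $s\otimes w$ to $\phi_vs\otimes w+s\otimes w\otimes v$, and $s\otimes w\otimes v'$ to $\phi_vs\otimes w\otimes v'$. So \eqref{eq:key} says precisely that $\Psi$ is a morphism of $L$-twisted Higgs sheaves. By Lemmas \ref{lem:tensor} and \ref{lem:SJ}, its source is semistable of slope $\mu(F)$. Every non-zero invariant subsheaf of $F''$ has smaller slope. Hence $\Psi=0$.

As $\sigma=0$, the subsheaf $F$ is constant along the generic fibre of $\pi$. Being saturated, it equals $\pi^*F_0$ for a subbundle $F_0\subset E$. As $F$ is preserved by $\phi_v$ for every line $L$, the subbundle $F_0$ is $\phi$-invariant. By \eqref{eq:degrees}, $\mu(F_0)=\mu(F)>\mu(E)$, contradicting the semistability of $(E,\phi)$.
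\end{proof}

\section{Representations and Higgs bundles}\label{sec:reps}

\subsection{Hermitian groups}\label{sub:groups}

Let $\cD$ be an irreducible bounded symmetric domain of rank $r$ and dimension $d$, and $G$ the identity component of its automorphism group. Normalize the invariant K\"ahler form $\omega$ so that the minimum of the holomorphic sectional curvature is $-1$. Its Ricci form is then $-\frac c2\omega$, where $c$ is a positive integer, the genus of $\cD$. For the ball $\BB^n$ we write $\omega_\BB$, and $c=n+1$.

The complexified Lie algebra of $G$ is graded,
$$
\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1 ,
$$
by the eigenvalues of an element $\zeta$ spanning the centre of $\fg_0$. Here $\fg_0$ is the Lie algebra of the complexified isotropy group $G_0$, and $\fg_1$ is the holomorphic tangent space. We use the following standard facts (see \cite{Sa,BGR}).
\begin{enumerate}
\item[(a)] The $G_0$-orbits in $\fg_1$ are classified by a \emph{rank} $\varrho\in\{0,\dots,r\}$.
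\item[(b)] An element $e\in\fg_1$ of rank $\varrho>0$ belongs to an $\mathfrak{sl}_2$-triple $(e,2x,e')$ with $x\in\fg_0$ and $e'\in\fg_{-1}$. We put $x=0$ if $e=0$. The eigenvalues of $\ad x$ on $\fg_1$ lie in $\{0,\frac12,1\}$, and their sum is $\varrho c/2$.
\item[(c)] If $\varrho=r$, the eigenvalue $0$ does not occur, so $\ad e$ is injective on $\fg_{-1}$. If moreover $\cD$ is of tube type, then $x=\zeta$ and $2d=rc$.
\item[(d)] If $\cD$ is not of tube type, $G$ is locally isomorphic to $\SU(p,q)$ with $p<q$, to $\SO^*(4r+2)$ with $r\geq2$, or to $E_{6(-14)}$.
\end{enumerate}

\subsection{The Toledo invariant}\label{sub:toledo}

Let $X$ be a normal projective variety of dimension $n\geq2$, with log canonical singularities and ample canonical divisor $K_X$. Let $U$ be a Zariski open subset of its smooth locus whose complement in $X$ has codimension at least two. Let $\widetilde U$ be the universal cover of $U$.

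By a theorem of Guenancia \cite{G}, the tangent sheaf of $X$ is semistable with respect to $K_X$. Fix a sufficiently large and divisible integer $a$. A \emph{test curve} is a smooth complete intersection $C\subset U$ of $n-1$ members of $|aK_X|$ such that $T=T_U|_C$ is semistable. By Flenner's restriction theorem \cite{F}, the general complete intersection is a test curve. Hence the tangent lines of test curves are dense in $\PP(T_U)$. The class $[C]/a^{n-1}$ corresponds to $c_1(K_X)^{n-1}$ under $H_2(U,\mathbb Q)\cong H^{2n-2}(X,\mathbb Q)$.

\begin{definition}
The \emph{Toledo invariant} of a representation $\rho:\pi_1(U)\to G$ is
$$
\tau(\rho)=\frac1{2\pi a^{n-1}}\int_Cf^*\omega ,
$$
where $f:\widetilde U\to\cD$ is any smooth $\rho$-equivariant map and $C$ is a test curve.
\end{definition}

This is a characteristic number, so it is independent of the choices and invariant under deformations of $\rho$. It agrees, up to normalization, with the invariant of \cite{KM2,CG}.

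We call $\rho$ \emph{reductive} if the Zariski closure of its image is reductive. Otherwise its image lies in a proper parabolic subgroup. Projecting to a Levi factor of a minimal such subgroup then deforms $\rho$ to a reductive representation that commutes with a non-trivial hyperbolic element of $G$.

\subsection{Pluriharmonic maps}\label{sub:pluriharmonic}

\begin{lemma}\label{lem:pluriharmonic}
If $\rho$ is reductive, there is a $\rho$-equivariant pluriharmonic map $f:\widetilde U\to\cD$.
\end{lemma}

\begin{proof}
A semisimple flat bundle on a smooth quasi-projective variety has a pluriharmonic metric, by the theorem of Corlette, Jost--Zuo and Mochizuki \cite{C,JZ,Mo}. Applied to $\operatorname{Ad}\rho$, this gives an equivariant pluriharmonic map $f_0$ to the space of hermitian metrics on $\fg$. That space contains $\cD$ as a totally geodesic submanifold. Let $f$ be the composition of $f_0$ with the nearest point projection to $\cD$.

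On a test curve, $f_0$ is harmonic and so minimizes the energy. The projection is equivariant and does not increase lengths, so $f$ also minimizes the energy. Thus $f$ is harmonic along every test curve. Since their tangent lines are dense, $f$ is pluriharmonic.
\end{proof}

The map $f$ defines a principal $G_0$-bundle $\cE$ on $U$ with a connection, and $\cE(\fg_1)=f^*T_\cD$. Write the $(1,0)$-part of $df$ as
$$
\phi=\beta+\gamma,\qquad \beta:T_U\to\cE(\fg_1),\quad\gamma:T_U\to\cE(\fg_{-1}).
$$
Pluriharmonicity means that $\bar\partial\phi=0$. Differentiating again gives $[[\bar\phi_x,\bar\phi_y],\phi_x]=0$, and pairing this with $\phi_y$ gives $[\phi_x,\phi_y]=0$. So $\cE$ and $\phi$ are holomorphic, and $\phi$ is commuting. The map $f$ is holomorphic if and only if $\gamma=0$.

Restrict these data to a test curve $C$, keeping all the components of $\phi$. Let $G'$ be the finite cover of $G$ contained in the simply connected complex group. The obstruction to lifting $\rho|_{\pi_1(C)}$ to $G'$ is killed by a finite \'etale cover of $C$. We replace $C$ by such a cover, on which $T$ remains semistable.

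Every representation of $G'$ now gives a commuting $T$-twisted Higgs bundle $(E,\phi)$ of degree $0$ on $C$. The restriction $\theta$ of $\phi$ to $T_C\subset T$ has a harmonic metric. A $\phi$-invariant subsheaf is $\theta$-invariant, so $(E,\phi)$ is semistable by Lemma \ref{lem:harmonic}(i), and Theorem \ref{thm:P} applies to it.

We keep the notation of Section \ref{sec:P}, and set $t=\frac1{2\pi}\int_Cf^*\omega$. Then
\begin{equation}\label{eq:t}
\deg\cE(\fg_{\pm1})=\mp\frac{ct}2,\qquad\qquad
\frac t\lambda=\frac{(n+1)\,\tau(\rho)}{2K_X^n}.
\end{equation}

\section{Milnor--Wood inequality}\label{sec:MW}

In this section we prove our main result.

\begin{theorem}\label{thm:MW}
Let $X$ be a log canonical projective variety of dimension $n\geq2$ with $K_X$ ample, and $U\subset X$ as in \S\ref{sub:toledo}. Let $G$ be as in \S\ref{sub:groups}, of rank $r$. Every representation $\rho:\pi_1(U)\to G$ satisfies
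\begin{equation}\label{eq:MW}
|\tau(\rho)|\leq\frac{2r}{n+1}\,K_X^n .
\end{equation}
Equality holds if and only if there is a $\rho$-equivariant holomorphic or antiholomorphic local diffeomorphism $f:\widetilde U\to Y$, where $Y\subset\cD$ is a totally geodesic complex submanifold isomorphic to $\BB^n$, of holomorphic sectional curvature $-1/r$.

In that case $\rho$ is reductive, and $f$ is the only equivariant pluriharmonic map to $\cD$. Moreover, either $G$ is locally isomorphic to $\SU(r,q)$ with $q\geq nr$, or $n=2$ and $G$ is locally isomorphic to $E_{6(-14)}$.
\end{theorem}

Reversing the complex structure of $\cD$ if necessary, we assume that $\tau(\rho)\geq0$. Until the end of \S\ref{sub:uniformization} we also assume that $\rho$ is reductive, and use the notation of \S\ref{sub:pluriharmonic}. By \eqref{eq:t}, the inequality to be proved is $t\leq r\lambda$. We call $\rho$ \emph{maximal} if $t=r\lambda$.

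\subsection{Semistability implies the inequality}

Once Theorem \ref{thm:P} is available, the argument for curves \cite{BGR,BCGT} can be run on $P$, as was done for ball quotients in \cite{KM3,CM}.

\begin{proposition}\label{prop:inequality}
Let $\varrho$ be the rank of $\beta_v$ for a general vector $v$ in the total space of $T$. Then $t\leq\varrho\lambda$. If $\cD$ is of tube type and $\varrho=r$, then $t\leq rm<r\lambda$.
\end{proposition}

\begin{proof}
At a general point of $P$, let $v$ span $L$, put $e=\beta_v$, and take $x$ as in \S\ref{sub:groups}(b). For $j\in\frac12\mathbb Z$, let $W_j\subset\fg$ be the sum of the eigenspaces of $\ad x$ with eigenvalue $\geq j$. This is the weight filtration of the nilpotent operator $\ad e$. So it depends only on the line spanned by $e$, and it is compatible with the grading of $\fg$. It extends to a filtration of each $\pi^*\cE(\fg_i)$ by saturated subsheaves. Let $N_{i,j}$ be the graded piece of index $j$, and $d_{i,j}$ its degree.

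Let $F_s\subset\pi^*\cE(\fg)$ be the subsheaf corresponding to $\bigoplus_i(\fg_i\cap W_{i-s})$. This is the sum of the eigenspaces of $\ad(\zeta-x)$ with eigenvalue $\leq s$. The element $e$ has eigenvalue $0$, and by (b) all the eigenvalues on $\fg_{-1}$ are $\leq0$. So $F_s$ is preserved by both $\ad\beta_v$ and $\ad\gamma_v$. Theorem \ref{thm:P} gives $\deg F_s\leq0$. Summing by parts over $s\in\frac12\mathbb Z$,
\begin{equation}\label{eq:first}
\sum_{i,j}(i-j)\,d_{i,j}=-\tfrac12\sum_s\deg F_s\geq0 .
\end{equation}

For $j>0$, the morphism $(\ad\beta)^{2j}:N_{i,-j}\otimes L^{2j}\to N_{i+2j,j}$ is generically an isomorphism. By \eqref{eq:degrees}, $d_{i+2j,j}-d_{i,-j}\geq-2j\lambda\rk N_{i,-j}$. Multiplying by $j$ and summing,
\begin{equation}\label{eq:second}
\sum_{i,j}j\,d_{i,j}\geq-\lambda\tr\big((\ad x)^2\big).
\end{equation}
The element $\zeta-x$ commutes with $e$, and $x\in[e,\fg]$. So $\zeta-x$ and $x$ are orthogonal for the Killing form, and by (b),
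$$
\tr\big((\ad x)^2\big)=\tr(\ad x\ad\zeta)=2\tr(\ad x|_{\fg_1})=\varrho c .
$$
On the other hand, $\sum i\,d_{i,j}=-ct$ by \eqref{eq:t}. Adding \eqref{eq:first} and \eqref{eq:second} gives $-ct\geq-\lambda\varrho c$, which is the first assertion.

Suppose that $\cD$ is of tube type and $\varrho=r$. By (c), the determinant of $(\ad\beta)^2:\pi^*\cE(\fg_{-1})\otimes L^2\to\pi^*\cE(\fg_1)$ is non-zero. So the class $2d\,\xi-ct\,\eta$ is effective. Intersecting with the nef class $\xi_0^{n-1}$ gives $ct\leq2dm=rcm$. Finally $m<\lambda$, because $n\geq2$.
\end{proof}

This proves \eqref{eq:MW}. It also shows that, if $\rho$ is maximal, then $\varrho=r$ and $\cD$ is not of tube type.

\subsection{Maximality implies holomorphicity}

\begin{proposition}\label{prop:holomorphic}
If $\rho$ is maximal, then $f$ is holomorphic. Moreover, either $G'=\SU(r,q)$ with $q\geq nr$, or $G'=E_{6(-14)}$ and $n=2$.
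\end{proposition}

We go through the list in \S\ref{sub:groups}(d). By the density of tangent lines, it suffices in each case to show that $\gamma$ vanishes on the tangent bundle of every test curve. We shall use the following estimate twice.

\begin{lemma}\label{lem:positive}
Let $\Delta$ be a line bundle on $C$ of degree $j\lambda$, with $j\geq2$. Let $R_0$ be a non-zero locally free quotient of $\Delta\otimes\Sym^jT$, and $R_1$ a locally free quotient of $R_0\otimes T$ with $\rk R_1<n\rk R_0$. Then $\deg R_0+\deg R_1>0$.
\end{lemma}

\begin{proof}
Put $u=j(\lambda-m)$. Since $2(n-1)\geq n$, we have $u\geq nm/(n+1)$. By \eqref{eq:quotient}, $\deg R_0+\deg R_1\geq u\rk R_0+(u-m)\rk R_1$. If $u\geq m$ this is positive. If $u<m$ it is strictly greater than $((n+1)u-nm)\rk R_0\geq0$.
\end{proof}

\subsubsection{The groups $\SU(p,q)$}

Here $r=p$ and $c=p+q$. The standard representation, or its dual, gives a Higgs bundle $V\oplus W$ with $\rk V=p$ and $\cE(\fg_1)=\Hom(V,W)$. Thus
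$$
\beta:V\otimes T\to W,\qquad\gamma:W\otimes T\to V .
$$
By \eqref{eq:t}, $t=2\deg V$, so $\mu(V)=\lambda/2$. As $\varrho=p$, the map $\beta_v$ is injective for general $v$.

The operators $\psi_{xy}=\gamma_x\beta_y$ make $V$ a $\Sym^2T$-twisted Higgs bundle. It is semistable. Indeed, if $V'\subset V$ is $\psi$-invariant, then $\pi^*V'\oplus\beta(\pi^*V'\otimes L)$ is an invariant subsheaf on $P$, of degree $2\deg V'-\lambda\rk V'$. This is $\leq0$ by Theorem \ref{thm:P}. By Lemma \ref{lem:tensor}, $(V\otimes T,\psi\otimes1)$ is then semistable, of slope $\lambda/2-m<0$.

Let $N\subset V\otimes T$ be the kernel of $\beta$. Commutativity gives $\beta_z\psi_{xy}=\beta_y\gamma_x\beta_z$, so $N$ is $\psi\otimes1$-invariant. Hence $\deg N<0$ unless $N=0$. But $V\oplus\beta(V\otimes T)$ is $\phi$-invariant, so
$$
0\geq\deg V+\deg(V\otimes T)-\deg N=\tfrac{(n+1)p\lambda}2-npm-\deg N=-\deg N .
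$$
Therefore $N=0$, and in particular $q\geq np$.

For any local section $s$ of $W$, the relation $\beta_x\gamma_y=\beta_y\gamma_x$ says that $\gamma_ys\otimes x-\gamma_xs\otimes y$ lies in $N$. Taking $x$ and $y$ linearly independent, we get $\gamma=0$.

\subsubsection{The groups $\SO^*(4r+2)$, $r\geq2$}

Here $c=4r$. The standard representation gives a Higgs bundle $V\oplus V^*$, with $\rk V=2r+1$ and $\cE(\fg_1)=\Lambda^2V^*\subset\Hom(V,V^*)$. By \eqref{eq:t}, $\deg V=t=r\lambda$.

For general $v$, the skew form $\beta_v$ has rank $2r$. Its kernel is the line spanned by the vector of Pfaffians $\beta_v^{\,r}\in\Lambda^{2r}V^*=V\otimes\det V^*$. These vectors define a morphism $\det V\otimes\Sym^rT\to V$. Let $R_0$ be its image, and $R_1=\beta(R_0\otimes T)$.

As above, $\gamma_x\beta_y$ preserves each $\ker\beta_v$, and hence preserves $R_0$. So $R_0\oplus R_1$ is $\phi$-invariant. The kernel of $R_0\otimes T\to R_1$ contains $(\ker\beta_v)\otimes v$ for general $v$, so $\rk R_1<n\rk R_0$. By Lemma \ref{lem:positive}, $R_0\oplus R_1$ has positive degree, which contradicts semistability. These groups therefore have no maximal representations.

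\subsubsection{The group $E_{6(-14)}$}

Here $r=2$, $c=12$ and $d=16$. One of the $27$-dimensional representations gives a Higgs bundle
$$
A_0\oplus A_1\oplus A_2
$$
with summands of ranks $10,16,1$, on which $\zeta$ acts by $-\frac23,\frac13,\frac43$. The field $\beta$ raises the index by one, and $\gamma$ lowers it by one.

The centre of $G_0$ is one-dimensional, so the slope of the bundle associated to an irreducible module is proportional to the eigenvalue of $\zeta$. By \eqref{eq:t} with $t=2\lambda$, the factor is $\mu(\cE(\fg_1))=-3\lambda/4$. In particular $\deg A_2=-\lambda$.

The bundle $A_0$ carries a non-degenerate quadratic form $\langle\,,\rangle$ with values in a line bundle. The space $\fg_1$ is a half-spin representation of $\operatorname{Spin}(10)$, and it maps $A_0$ to $A_1$ by Clifford multiplication. We use the following facts (see \cite{I}).
\begin{itemize}
\item The kernel in $A_0$ of a non-zero spinor is isotropic.
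\item For a spinor $e$ of rank two, that is, a non-pure spinor, this kernel is a line. It is spanned by the vector that represents the linear form $e^2:A_0\to A_2$.
\end{itemize}
So there is a morphism $\nu:\Delta\otimes\Sym^2T\to A_0$ with
$$
\beta_x\beta_y|_{A_0}=\langle\nu(xy),\,\cdot\,\rangle,\qquad\phi_v\,\nu(v^2)=0 ,
$$
such that $\nu(v^2)$ spans $\ker\beta_v|_{A_0}$ for general $v$. The line bundle $\Delta$ has $\zeta$-eigenvalue $-\frac83$, and hence degree $2\lambda$. We omit it from pointwise formulas.

Let $R_0$ be the image of $\nu$, and $R_{j+1}=\phi(R_j\otimes T)$. Then $R_j$ is a quotient of $\Delta\otimes\Sym^2T\otimes\Sym^jT$ in which all the elements $v^2\otimes vy$, $y\in\Sym^{j-1}T$, vanish. Their span is the image of the polarization operator
$$
\Sym^3T\otimes\Sym^{j-1}T\to\Sym^2T\otimes\Sym^jT .
$$
This is the lowering operator for the action of $\mathfrak{sl}_2$ on $\Sym(T\oplus T)$. For $j=3$ it maps weight $1$ to weight $-1$, so it is an isomorphism, and $R_3=0$. For $j=1$ it is injective, so $\rk R_1\leq2$ when $n=2$. For any $n$ we have $\rk R_1<n\rk R_0$.

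If $R_2=0$, then $R_0\oplus R_1$ is invariant, and it has positive degree by Lemma \ref{lem:positive}. This is impossible, so $R_2\neq0$.

The subsheaf $R_2\subset A_0\oplus A_2$ is killed by $\phi$. A non-zero element of $R_2\cap A_0$ would span $\ker\beta_v|_{A_0}$ for all general $v$. It would then span $R_0$ generically, forcing $R_1=R_2=0$. Hence $R_2$ injects into $A_2$. By \eqref{eq:quotient},
$$
-\frac{4m}{n+1}=2\lambda-4m\leq\deg R_2\leq\deg A_2=-\frac{2nm}{n+1},
$$
and so $n=2$.

Since $R_2\to A_2$ is non-zero, the pull-back of $\langle\,,\rangle$ to $\Sym^2T$ is non-zero. It vanishes on the conic of squares, so it is non-degenerate. Thus $R_0$ has rank $3$ and is not isotropic. Now $\lambda=4m/3$, and \eqref{eq:quotient} shows that the invariant subsheaf $R=R_0\oplus R_1\oplus R_2$ satisfies
$$
\deg R\geq3\cdot\frac{2m}3-2\cdot\frac m3-\frac{4m}3=0 .
$$
By Lemma \ref{lem:harmonic}(i), $R$ is a subbundle preserved by $\theta^*$, with a harmonic metric. By Lemma \ref{lem:harmonic}(ii), $\theta^*R_0=0$.

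Let $w$ be tangent to $C$. The adjoint of $\beta_w$ lies in $\fg_{-1}$ and kills $A_0$. The adjoint of $\gamma_w$ lies in $\fg_1$. It is therefore a spinor whose kernel contains the non-isotropic subspace $R_0$, and so it is zero. This completes the proof of Proposition \ref{prop:holomorphic}. \qed

\subsection{Holomorphicity implies uniformization}\label{sub:uniformization}

The next argument is in the spirit of the work of Viehweg and Zuo on the Arakelov equality \cite{VZ}. It is the same for all groups.

\begin{lemma}\label{lem:parallel}
Suppose that $\rho$ is maximal. Then, at every point of a test curve $C$, the element $\beta_v$ has rank $r$ for all non-zero $v\in T$. Moreover, the subbundle $\beta(T)\subset\cE(\fg_1)$ is parallel along $C$.
\end{lemma}

\begin{proof}
Consider the representation $\Lambda^d\fg$, and a vector $\delta$ spanning $\Lambda^d\fg_{-1}$. Let $k=rc$. If $e\in\fg_1$ has rank $\varrho$, then by \S\ref{sub:groups}(b) $\delta$ is a lowest weight vector of weight $-\varrho c$ for the corresponding triple. Hence $e^{k+1}\delta=0$ for all $e$, and $e^k\delta\neq0$ exactly when $e$ has rank $r$. Also, $e\mapsto e\delta$ is injective.

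The line bundle $\Delta=\det\cE(\fg_{-1})$ has degree $k\lambda/2$. Let $R_j\subset\cE(\Lambda^d\fg)$ be the image of $\Delta\otimes\Sym^jT$ under $\beta^j$, and $r_j$ its rank. The $R_j$ lie in different eigenbundles of $\zeta$, and they vanish for $j>k$. Since $\gamma=0$, the sum $R=\bigoplus_{j=0}^kR_j$ is invariant. By \eqref{eq:quotient},
\begin{equation}\label{eq:degR}
\deg R\geq\frac m{n+1}\sum_{j=0}^k\big(kn-(n+1)j\big)\,r_j .
\end{equation}

The $r_j$ form the Hilbert function of a graded quotient of a polynomial ring in $n$ variables. They therefore satisfy Macaulay's inequality
\begin{equation}\label{eq:macaulay}
(j+1)\,r_{j+1}\leq(n+j)\,r_j .
\end{equation}
To see this, pass to an initial ideal, and count the pairs formed by a monomial of degree $j+1$ outside the ideal and a variable dividing it. Weight each pair by the exponent of that variable. The total is $(j+1)r_{j+1}$. Dividing by the variable gives a monomial of degree $j$ outside the ideal, and each of these accounts for weight at most $n+j$.

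The sum in \eqref{eq:degR} equals
$$
\sum_{j=0}^{k-1}(k-j)\big((n+j)r_j-(j+1)r_{j+1}\big)\geq0 .
$$
By semistability, $\deg R=0$ and equality holds in \eqref{eq:macaulay} for all $j<k$. As $r_0=1$, it follows that $\Delta\otimes\Sym^jT\to R_j$ is an isomorphism for all $j\leq k$.

By Lemma \ref{lem:harmonic}(i), $R$ is a parallel subbundle, and hence so is each $R_j$. The case $j=k$ gives the first assertion. The case $j=1$ gives the second, because $R_1=\Delta\otimes\beta(T)$.
\end{proof}

Suppose that $\rho$ is maximal. By Proposition \ref{prop:holomorphic}, $f$ is holomorphic and $df=\beta$. The analytic subset of $U$ on which $df$ is not injective misses the test curves. It has codimension at least two, since a hypersurface in $U$ extends to $X$ by the Remmert--Stein theorem, and then meets every test curve.

Outside this subset, the second fundamental form of $f$ vanishes in a dense set of directions, by Lemma \ref{lem:parallel}. So $f$ is totally geodesic. By analyticity, $f(\widetilde U)$ lies in a complete totally geodesic complex submanifold $Y\subset\cD$ of dimension $n$. The Jacobian of $f:\widetilde U\to Y$ has no zeros in codimension one, and hence no zeros at all.

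By Lemma \ref{lem:parallel}, all non-zero tangent vectors of $Y$ at a suitable point have rank $r$. By \S\ref{sub:groups}(c), any two of them satisfy $[e_1,\bar e_2]\neq0$. So the Hermitian symmetric space $Y$ has strictly negative bisectional curvature, and is therefore a ball.

Write $\omega|_Y=\kappa\,\omega_\BB$, so that $Y$ has holomorphic sectional curvature $-1/\kappa$. Since $f$ is a local isomorphism, $c_1(K_U)$ is represented by $\frac{n+1}{4\pi\kappa}f^*\omega$. Integrating over $C$ gives
\begin{equation}\label{eq:kappa}
t=\kappa\lambda .
\end{equation}
Hence $\kappa=r$.

Finally we prove uniqueness. Let $f'$ be another equivariant pluriharmonic map. On a test curve $C$, both maps are harmonic. By convexity of the energy \cite{H}, the initial velocity $b$ of the geodesic homotopy from $f$ to $f'$ spans a plane of zero curvature with each vector of $df(T_C)$. That is, $[b,\beta_w]=0$ for $w\in T_C$. Write $b=b_1+\bar b_1$, with $b_1\in\fg_1$. Then $[\beta_w,\bar b_1]=0$, so $b=0$ by \S\ref{sub:groups}(c). Thus $f'=f$ on all test curves, and so everywhere.

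\subsection{End of the proof}

Let $\rho$ now be arbitrary. If it is not reductive, we deform it as in \S\ref{sub:toledo} to a reductive representation $\rho'$ that commutes with a hyperbolic element $g\neq1$. Then $\tau(\rho)=\tau(\rho')$, which gives \eqref{eq:MW}.

If equality held, $\rho'$ would be maximal. Its pluriharmonic map $f$ would be unique, so $gf=f$. This is impossible, because $g$ has no fixed point in $\cD$. Hence equality implies that $\rho$ is reductive, and the conclusions of Proposition \ref{prop:holomorphic} and \S\ref{sub:uniformization} apply to it.

Conversely, given a map $f$ as in the theorem, the computation \eqref{eq:kappa} shows that equality holds in \eqref{eq:MW}. This proves Theorem \ref{thm:MW}. \qed

\section{Examples}\label{sec:examples}

\subsection{Manifolds of general type}

Let $Z$ be a smooth projective variety of general type. Its canonical model $X$ exists by \cite{BCHM}. It has canonical singularities, and $K_X^n$ is the volume $\operatorname{vol}(K_Z)$. By Takayama's theorem \cite{T}, $\pi_1(Z)\cong\pi_1(X)$. This group is a quotient of $\pi_1(U)$, where $U$ is the smooth locus of $X$. So its representations have a Toledo invariant.

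\begin{corollary}\label{cor:general-type}
Let $Z$ be a smooth projective variety of general type and dimension $n\geq2$. Every representation $\rho:\pi_1(Z)\to G$ satisfies
$$
|\tau(\rho)|\leq\frac{2r}{n+1}\operatorname{vol}(K_Z).
$$
Equality holds if and only if the canonical model of $Z$ is a smooth quotient of $\BB^n$ and there is a $\rho$-equivariant holomorphic or antiholomorphic totally geodesic embedding $f:\BB^n\to\cD$ with $f^*\omega=\pm r\,\omega_\BB$.
\end{corollary}

\begin{proof}
Only the necessity of the condition needs an argument. Suppose that equality holds, say with $\tau(\rho)>0$, and let $f$ be given by Theorem \ref{thm:MW}. It descends to the preimage of $U$ in the universal cover $\widetilde X$. Since $\widetilde X$ is normal, it extends to an equivariant holomorphic map $f:\widetilde X\to Y$, which takes values in the open ball by the maximum principle.

The bundle $f^*T_Y$ descends to $X$, and agrees over $U$ with the reflexive sheaf $T_X$. So $T_X$ is locally free, and $X$ is smooth by \cite[Theorem 6.1]{GKKP}. The Jacobian of $f$ has no zeros in codimension one, so $f$ is a local isomorphism. The pulled back metric is complete, since $X$ is compact. Hence $f$ is a covering of the ball $Y$, and so an isomorphism.
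\end{proof}

\subsection{Complex hyperbolic lattices}

Let $\Gamma\subset\SU(n,1)$ be a lattice, with $n\geq2$, and $\rho:\Gamma\to G$ a representation. Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index, and $U=\Gamma'\backslash\BB^n$.

Burger and Iozzi \cite{BI1} use bounded cohomology to represent the class of $f^*\omega$ by a bounded closed $2$-form $\vartheta$ on $U$. Their invariant is
$$
i_\rho=\frac{\int_U\vartheta\wedge\omega_\BB^{n-1}}{\int_U\omega_\BB^n}.
$$
It satisfies $|i_\rho|\leq r$, and $\rho$ is called maximal if equality holds.

\begin{corollary}\label{cor:lattices}
Let $\Gamma\subset\SU(n,1)$ be any lattice, with $n\geq2$, and let $\rho:\Gamma\to G$ be maximal. Then there is a $\rho$-equivariant holomorphic or antiholomorphic totally geodesic embedding $f:\BB^n\to\cD$ with $f^*\omega=\pm r\,\omega_\BB$. Consequently
$$
\rho(g)=\iota(g)\,\rho_0(g)\qquad\text{for all }g\in\Gamma,
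$$
where $\iota:\SU(n,1)\to G$ is the homomorphism induced by $f$, and $\rho_0$ is a representation in a compact group that centralizes its image.

The group $G$ is locally isomorphic either to $\SU(r,q)$ with $q\geq nr$, or, when $n=2$, to $E_{6(-14)}$. In particular, $\Gamma$ has no maximal representation in a group of tube type.
\end{corollary}

\begin{proof}
Let $X$ be the minimal compactification of $U$, obtained by adding finitely many cusps. It is normal and projective. Its toroidal resolution has a smooth boundary $D$, and $K+D$ is the pull-back of the ample line bundle $K_X$ (see \cite{Mk}, which includes the non-arithmetic case). So $X$ is log canonical, and Theorem \ref{thm:MW} applies.

We first compare the two invariants. The metric of the ball induces a metric on $K_U$, with Chern form $\frac{n+1}{4\pi}\omega_\BB$. Near a cusp, the logarithm of the norm of a local generator of $K_X$ is a multiple of a Busemann function, so it has bounded differential. Cutting this function off, we obtain a metric on $K_X$ that is flat near the cusps. Its Chern form $\omega_0$ has compact support in $U$, and differs from $\frac{n+1}{4\pi}\omega_\BB$ by the differential of a bounded form.

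As $U$ is complete and has finite volume, Gaffney's version of Stokes' theorem \cite{Ga} allows us to replace $\frac{n+1}{4\pi}\omega_\BB$ by $\omega_0$ in the integrals defining $i_\rho$. Since $\omega_0^{n-1}$ is Poincar\'e dual to $[C]/a^{n-1}$, we obtain
$$
i_\rho=\frac{(n+1)\,\tau(\rho|_{\Gamma'})}{2K_X^n}.
$$

Thus $\rho|_{\Gamma'}$ gives equality in \eqref{eq:MW}, say with $\tau>0$. Let $f:\BB^n\to Y$ be the resulting holomorphic map. The Schwarz--Pick lemma gives $f^*\omega\leq r\,\omega_\BB$. By maximality, both sides have the same integral over every test curve. So they agree on a dense set of tangent vectors, and hence everywhere. Up to the factor $r$, the map $f$ is a local isometry between complete simply connected manifolds, and so it is an isomorphism onto $Y$.

For $g\in\Gamma$, the map $\rho(g)^{-1}\circ f\circ g$ is holomorphic and $\Gamma'$-equivariant. It equals $f$ by uniqueness, so $f$ is $\Gamma$-equivariant. Finally, $\rho_0(g)=\iota(g)^{-1}\rho(g)$ fixes $Y$ pointwise. The pointwise stabilizer of $Y$ is compact, and it commutes with the transvections along $Y$, which generate the image of $\iota$.
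\end{proof}

Both types of target do occur, through the diagonal embedding of $\SU(n,1)$ in $\SU(nr,r)$ and the inclusion of $\SU(4,2)$ in $E_{6(-14)}$ (see \cite{KM3,CM}).

\subsection{Holomorphic chains}

Recall that a holomorphic chain $F_k\to\cdots\to F_0$ on a curve is \emph{$\alpha$-semistable} if no subchain has larger $\alpha$-slope, where the $\alpha$-slope is
$$
\frac{\sum_i(\deg F_i+\alpha_i\rk F_i)}{\sum_i\rk F_i}.
$$

\begin{corollary}\label{cor:chains}
Let $C$, $T$ and $\lambda$ be as in Section \ref{sec:P}. Let $E=\bigoplus_iE_i$ be a semistable commuting $T$-twisted Higgs bundle, with $\phi(E_i\otimes T)\subset E_{i-1}$. Then there are a smooth projective curve $B$, an integer $b>0$, and a holomorphic chain $(F_i)$ on $B$ which is $\alpha$-semistable for $\alpha_i=ib\lambda$ and satisfies
$$
\rk F_i=\rk E_i,\qquad \deg F_i+\alpha_i\rk F_i=b\deg E_i .
$$
\end{corollary}

\begin{proof}
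By Theorem \ref{thm:P} and Lemma \ref{lem:restriction}, $\pi^*E$ is semistable on a general complete intersection curve $B\subset P$ of class $b\,h^{n-1}$, for a suitable $b$. Take $F_i=(\pi^*E_i\otimes L^i)|_B$. Subchains of $(F_i)$ correspond to graded invariant subsheaves of $\pi^*E|_B$. Under this correspondence the $\alpha$-slope is the ordinary slope, by \eqref{eq:degrees}.
\end{proof}

The necessary conditions for the existence of semistable chains in \cite[Proposition 4]{GH} (see also \cite[\S2.2]{BGGH}) are homogeneous in the degrees and the parameters, and do not involve the genus. Apply the corollary to the Higgs bundle of a polarized complex variation of Hodge structure on $U$, restricted to a test curve, with $X$ and $U$ as in \S\ref{sub:toledo}. It follows that the ranks of the Hodge bundles, and their degrees with respect to $K_X$, satisfy all the inequalities that these conditions give on a curve of genus $g$, with $2g-2$ replaced by $2K_X^n/(n+1)$.

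\end{document}
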